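\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[DIV=12]{typearea}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ord}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tL}{\widetilde L}
\newcommand{\tH}{\widetilde H}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
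\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\av{\langle}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Validity of Whitham's Modulation Equations in Sobolev Spaces\\ for Generalised and Fractional KdV Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Whitham's equations are the standard description of slowly modulated periodic waves in dispersive media. Their justification for non-analytic modulations has relied on complete integrability or on a gauge symmetry. We prove their validity for generalised and fractional Korteweg-de Vries (KdV) equations, which in general have neither. If the wave trains satisfy a robust form of spectral stability, then every smooth solution of Whitham's equations describes true solutions on its whole interval of smooth existence. The description persists under initial perturbations of polynomial size in a Sobolev norm. We verify the stability condition for small waves under an explicit inequality, and for waves of arbitrary amplitude when the equation is close to KdV. The two main steps are a local expansion of the fractional Laplacian at the harmonics of a curved phase, and the construction of a positive, almost conserved energy for the linearisation about the modulated wave.
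\end{abstract}

\section{Introduction}\label{sec:intro}

Dispersive equations typically have families of periodic travelling waves, and many of their solutions look locally like a member of such a family. In 1965 Whitham~\cite{Whi65} proposed that the local parameters obey a first-order system of averaged conservation laws. This system underlies the theory of undular bores and of modulational instability. We study it for
\begin{equation}\label{eq:KdV}
 \del_t u+\del_x\bigl(f(u)-\Lambda^s u\bigr)=0,\qquad \Lambda^s=(-\Delta)^{s/2},\quad s\in(1,2],
\end{equation}
where $u=u(x,t)\in\R$, $x\in\R$ and $f\in C^\infty(\R)$. The case $s=2$ is the generalised KdV equation. The wave trains $U(kx-\omega t;p)$ of \eqref{eq:KdV} depend on three parameters $p$, and Whitham's theory predicts solutions
\begin{equation}\label{eq:ansatz}
 u(x,t)\approx U\bigl(\eps^{-1}\phi(X,T);p(X,T)\bigr),\qquad X=\eps x,\quad T=\eps t,
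\end{equation}
with $\del_Tp+\del_XF(p)=0$. Neither the amplitude of $U$ nor the variation of $p$ tends to zero with $\eps$. A direct energy estimate therefore lets the error grow by a factor $\ee^{CT/\eps}$.

This difficulty has been overcome in special situations. For the KdV equation one can use inverse scattering~\cite{LL83,DVZ97}. For plane waves of non-linear Schr\"odinger equations the gauge symmetry removes the oscillation. There, validity is known for analytic data~\cite{Ger93,DS09,BKS20} and, in the hyperbolic case, in Sobolev spaces~\cite{Gre98,BKZ21}. Analyticity also allows one to beat the factor $\ee^{CT/\eps}$ for small $T$ by an exponentially small residuum~\cite{Ger93,Leb01}. Dissipative systems are treated in~\cite{DSSS09,NR10}, and a constant-coefficient model of the general dispersive problem in~\cite{DSS16}. For non-integrable equations of type \eqref{eq:KdV}, the published justifications concern the linearisation about one fixed wave, that is, its spectrum~\cite{JZ10,BNR14,CMP22} or its linear flow~\cite{ARS24}, the latter following the work~\cite{Rod18} on KdV. Recently, Bukieda and de Rijk~\cite{BdR26} proved non-linear stability of periodic KdV waves under localised perturbations. They point out that the generalised KdV equation lacks the conserved energy on which their method rests.

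Bridges, Kostianko and Zelik~\cite[Section 8]{BKZ21} expect Sobolev validity to extend to non-integrable equations with a strictly hyperbolic Whitham system. So one has to ask whether \eqref{eq:ansatz} holds for \eqref{eq:KdV}, for non-analytic $p$, and for as long as $p$ is smooth. Theorem~\ref{Thm:main} shows that it does when the wave trains are stable, and Theorem~\ref{Thm:examples} provides such waves. To our knowledge, this is the first result of this kind for the wave trains of a non-integrable dispersive equation without gauge symmetry.

Our starting point is the work of Kuehn and Throm~\cite{KT24} on the fractional Swift-Hohenberg equation. They Taylor expand the non-smooth symbol at each non-zero harmonic, where the operator becomes local, and treat the zero mode by scaling. They then close the argument with mode filters and an improved approximation, as in~\cite{SU17}. We carry this over to all harmonics of a curved phase. Since \eqref{eq:KdV} has no damped modes, their semi-group estimate has no counterpart here. We replace it by an energy built from the Bloch spectrum of the frozen waves.

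The paper is organised as follows. The rest of Section~\ref{sec:intro} contains the setting, the results and an abstract approximation lemma. Section~\ref{sec:strategy} introduces the approximation, the mode filters and the energy, and Section~\ref{sec:nonlin} deals with the non-linearity. We study the fractional Laplacian in Section~\ref{sec:frac}, construct the energy in Section~\ref{sec:lin} and estimate the residuum in Section~\ref{sec:res}. Section~\ref{sec:examples} verifies the stability condition.

\subsection{Fractional Laplacian and wave trains}

We write $D=-\im\del$, so that $\Lambda^s=\abs D^s$. For $s<2$ and functions with bounded derivatives of all orders $\ge0$, we use
\begin{equation}\label{eq:kernel}
 \Lambda^su(x)=c_s\,P.V.\!\int_\R\frac{u(x)-u(x')}{\abs{x-x'}^{1+s}}\dd x'.
\end{equation}
The mean of a function on $\T=\R/2\pi\Z$ is $\av{\cdot}$, and $(\cdot,\cdot)$ is the $L^2$ inner product. Constants in $\lesssim$ and $\Ord$ never depend on $\eps$ or on $t\in[0,T_*/\eps]$.

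A \emph{wave train} is a solution $U(kx-\omega t)$ with $k>0$ and with $U\in C^\infty(\T)$ even and non-constant. With $c=\omega/k$ and some $b\in\R$, it satisfies
\begin{equation}\label{eq:profile}
 k^s\Lambda^sU+cU-f(U)=b.
\end{equation}
We set $M=\av U$, $P=\frac12\av{U^2}$ and $\cZ=\{V\mid\av V=\av{UV}=0\}$. The Bloch operators of the linearisation are
\[
 L_\xi=\im k(D+\xi)H_\xi,\qquad H_\xi=k^s\abs{D+\xi}^s+c-f'(U)\qquad\text{on }L^2(\T).
\]
They have compact resolvent, and $H_0U'=0$. Our first condition is non-degeneracy.
\begin{enumerate}[label=(S\arabic*)]
 \item\label{S1} If $V\in\cZ$ and $H_0V\in\operatorname{span}\{1,U\}$, then $V\in\operatorname{span}\{U'\}$.
\end{enumerate}

\begin{lemma}\label{Lem:S1}
Condition \ref{S1} holds if and only if $0$ is an eigenvalue of $L_0$ of algebraic multiplicity three. In that case the nearby wave trains are smoothly parametrised by $p=(k,M,P)$.
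\end{lemma}
\begin{proof}
The range of $L_0$ lies in $\cZ$, which has codimension two. So the multiplicity exceeds that of $L_0|_{\cZ}$ by two. Moreover, $L_0V\in\operatorname{span}\{U'\}$ is equivalent to $H_0V\in\operatorname{span}\{1,U\}$. Thus \ref{S1} says that $0$ is an algebraically simple eigenvalue of $L_0|_\cZ$. The map $(V,\dot c,\dot b)\mapsto(H_0V+\dot cU-\dot b,\av V,\av{UV})$ on even functions is Fredholm of index zero, and it is injective by \ref{S1}. The implicit function theorem gives the last claim.
\end{proof}

Let $g'(u)=uf'(u)$. Whitham's equations for \eqref{eq:KdV} (see also~\cite{BHIS21}) are
\begin{equation}\label{eq:Whitham}
 \del_Tp+\del_XF(p)=0,\qquad F=\Bigl(\omega,\ \av{f(U)},\ \av{g(U)}-\tfrac{s+1}2k^s\av{U\Lambda^sU}\Bigr).
\end{equation}
An eigenvalue of $L_\xi$ is called \emph{definite} if the form $(H_\xi\cdot,\cdot)$ is positive or negative definite on its generalised eigenspace. Such an eigenvalue is purely imaginary, because $H_\xi L_\xi$ is skew-symmetric. We call a wave train \emph{stable} if it satisfies \ref{S1} and the following two conditions.
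\begin{enumerate}[label=(S\arabic*),start=2]
 \item\label{S2} The matrix $A=F'(p)$ has three distinct real eigenvalues.
 \item\label{S3} For $\abs\xi\le\frac12$, every eigenvalue $\lambda$ of $L_\xi$ with $(\xi,\lambda)\ne(0,0)$ is purely imaginary, and it is algebraically simple or definite.
\end{enumerate}
Condition \ref{S3} is spectral stability without collisions of opposite Krein signature, cf.~\cite{HK08}. It does not require $H_\xi$ to have a sign.

\subsection{Main result}

Let $\cP\subset\R^3$ be open, and let $U(\cdot\,;p)$, $p=(k,M,P)\in\cP$, be a smooth family of stable wave trains. Let $p$ solve \eqref{eq:Whitham} on $\R\times[0,T_*]$, with values in a compact set $\cK\subset\cP$ and with
\[
 \del_Xp\in C([0,T_*],H^r(\R))\qquad\text{for all }r.
\]
By \ref{S2}, all data of this class generate such a solution for some $T_*>0$. The states at $X=\pm\infty$ may differ. Choose $\phi$ with $\del_X\phi=k$ and $\del_T\phi=-\omega(p)$, and set $\sigma=1+3s/2$.

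\begin{theorem}\label{Thm:main}
Let $N\ge5$. There are $\eps_0,\delta_0,C>0$ and, for $\eps\in(0,\eps_0)$, smooth functions $\Psi(x,t)$ and $\vartheta_\eps(X,T)$ with the following properties. The phase shift $\vartheta_\eps$ vanishes at $T=0$ and is bounded with all derivatives, uniformly in $\eps$. For every $v_0$ with $\norm{v_0}_{H^\sigma}\le\delta_0\eps^3$, equation \eqref{eq:KdV} has a unique solution $u\in\Psi+C([0,T_*/\eps],H^\sigma)$ with $u(0)=\Psi(0)+v_0$. For all $t\in[0,T_*/\eps]$ it satisfies
\begin{gather}
 \norm{u(t)-\Psi(t)}_{H^\sigma}\le C\bigl(\eps^{-1}\norm{v_0}_{H^\sigma}+\eps^{N-2}\bigr),\label{eq:main1}\\
 \sup_{x\in\R}\,\abs[\big]{u(x,t)-U\bigl((\eps^{-1}\phi+\vartheta_\eps)(\eps x,\eps t);p(\eps x,\eps t)\bigr)}\le C\eps.\label{eq:main2}
\end{gather}
\end{theorem}

\begin{theorem}\label{Thm:examples}
\begin{enumerate}[label=\roman*)]
 \item Let $s\in(1,2]$, and let $(k,M)$ range over a compact subset of $(0,\infty)\times\R$ on which
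 \begin{equation}\label{eq:BF}
  k^sf'''(M)<\Bigl(\frac2{s+1}-\frac1{2^s-1}\Bigr)f''(M)^2.
 \end{equation}
 Then the wave trains $U=M+\alpha\cos\theta+\Ord(\alpha^2)$ are stable for all sufficiently small $\alpha>0$. For $f(u)=u^2$, condition \eqref{eq:BF} always holds.
 \item Let $s=2$ and $f(u)=3u^2+\delta f_1(u)$ with $f_1\in C^\infty(\R)$. Every compact set of cnoidal waves of the KdV equation $(\delta=0)$ continues to a set of stable wave trains for small $\abs\delta$.
\end{enumerate}
\end{theorem}

\begin{remark}
Neither $T_*$ nor $\del_Xp$ has to be small. For fixed $N$ the proof uses only finitely many derivatives of $p$, which we do not count. One cannot expect \eqref{eq:main1} without a stability hypothesis, in view of the non-linear instability results of~\cite{JLL19}. The theorem requires initial data prepared up to $\Ord(\eps^3)$, and it says nothing beyond the breaking time of \eqref{eq:Whitham}.
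\end{remark}

\subsection{Abstract approximation result}

Let $\Psi$ be bounded with all derivatives, and let the \emph{residuum} $\Res(\Psi)=-\del_t\Psi-\del_x(f(\Psi)-\Lambda^s\Psi)$ lie in $C([0,T_*/\eps],H^r)$ for all $r$. With $a=f'(\Psi)$ and $n(v)=f(\Psi+v)-f(\Psi)-av$, the error $v=u-\Psi$ solves
\begin{equation}\label{eq:error}
 \del_tv=\cA v-\del_xn(v)+\Res(\Psi),\qquad \cA v=\del_x(\Lambda^sv-av).
\end{equation}

\begin{lemma}\label{Lem:abstract}
Let $N\ge5$, and assume that there is a time-dependent quadratic form $\cE$ such that:
\begin{enumerate}[label=(A\arabic*)]
 \item\label{A1} $\norm v_{H^\sigma}^2\lesssim\cE(v)\lesssim\eps^{-2}\norm v_{H^\sigma}^2$;
 \item\label{A2} $\frac{\mathrm d}{\mathrm dt}\cE\lesssim\eps\cE+\eps^{-1}\cE^{1/2}(\cE+\norm{\Res(\Psi)}_{H^\sigma})$ along smooth solutions of \eqref{eq:error} with $\norm v_{H^\sigma}\le1$;
 \item\label{A3} $\norm{\Res(\Psi)}_{H^\sigma}\lesssim\eps^N$.
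\end{enumerate}
If $\eps$ and $\delta_0$ are small and $\norm{v_0}_{H^\sigma}\le\delta_0\eps^3$, then the solution with $v(0)=v_0$ exists on $[0,T_*/\eps]$ and satisfies \eqref{eq:main1}.
\end{lemma}
\begin{proof}
The multiplier $\del_x\Lambda^s$ is skew-adjoint and $\sigma>3/2$. So the energy method~\cite{Kat75} gives a unique local solution in $H^\sigma$. As long as its $H^\sigma$ norm is bounded, the solution can be continued, keeps any higher regularity and depends continuously on the data in $L^2$. We may therefore take $v_0$ smooth. While $\cE\le\eps^4$ we have $\frac{\mathrm d}{\mathrm dt}\cE\lesssim\eps\cE+\eps^{2N-3}$, and hence
\[
 \cE\lesssim\eps^{-2}\norm{v_0}_{H^\sigma}^2+\eps^{2N-4}\le(\delta_0^2+\eps^2)\eps^4.
\]
For small $\eps$ and $\delta_0$ the value $\eps^4$ is thus never reached.
\end{proof}

\section{Strategy and preparation}\label{sec:strategy}

We have to choose $\Psi$ and $\cE$ and to check \ref{A1}--\ref{A3}. The second variation of the Hamiltonian is almost conserved and controls high frequencies, but it has two defects. It has negative directions, and it degenerates along the phase mode $U'$, where $L_0$ in general has a Jordan block. A mode filter will remove the Jordan block. A smoothing correction will then make the form positive while keeping it almost conserved.

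\subsection{The function spaces}

Let $\cG$ be the space of smooth bounded functions $W(X,T,\theta)$ on $\R\times[0,T_*]\times\T$ such that all derivatives are bounded, and $\del_X^i\del_T^jW\in L^\infty_TL^2_XH^r_\theta$ for all $r$ and all $i+j\ge1$. Let $\cG_0$ be the subspace in which this also holds for $i=j=0$. Functions independent of $\theta$ are included; for instance $p\in\cG$. Functions depending on $\eps$ are said to belong to these spaces if the bounds are uniform in $\eps$.

We write $\Ord_m(\eps)$ for an operator whose norm $H^{r+m}(\R)\to H^r(\R)$ is $\Ord(\eps)$ for every $r\in\R$. Suppose that $\norm{[S,\ee^{\im\eta x}]}_{H^{r+m}\to H^r}\le C_S\abs\eta(1+\abs\eta)^l$ for all $\eta\in\R$. Fourier inversion for $W'$ then gives, for bounded $W=W(X)$,
\begin{equation}\label{eq:comm}
 \norm{[S,W(\eps\,\cdot)]}_{H^{r+m}\to H^r}\lesssim\eps\,C_S\int_\R(1+\abs\eta)^l\abs{\widehat{W'}(\eta)}\dd\eta\lesssim\eps\,C_S\norm{W'}_{H^{l+1}}.
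\end{equation}
In particular, $[\Lambda^s,W(\eps\,\cdot)]$ and $[\del\Lambda^s,W(\eps\,\cdot)]$ are $\Ord_s(\eps)$ for such $W\in\cG$.

\subsection{The approximation}

The following statement is proved in Section~\ref{sec:res}.

\begin{proposition}\label{Prop:approx}
There are $\phi_\eps=\phi+\eps\vartheta_\eps$ and $U_\eps(X,T,\theta)$, with $\vartheta_\eps\in\cG_0$, $\vartheta_\eps|_{T=0}=0$ and $\eps^{-1}(U_\eps-U(\theta;p))\in\cG_0$, such that
\[
 \Psi=U_\eps\bigl(\eps x,\eps t,\phi_\eps(\eps x,\eps t)/\eps\bigr),\qquad \Theta=(\del_\theta U_\eps)\bigl(\eps x,\eps t,\phi_\eps(\eps x,\eps t)/\eps\bigr)
\]
satisfy $\norm{\Res(\Psi)}_{H^r}+\norm{\del_t\Theta-\cA\Theta}_{H^r}\lesssim\eps^N$ for every $r$.
\end{proposition}

This gives \ref{A3} and shows that \eqref{eq:main1} implies \eqref{eq:main2}. We set $k_\eps=\del_X\phi_\eps$, $\omega_\eps=-\del_T\phi_\eps$ and $c_\eps=\omega_\eps/k_\eps$. We will often use the \emph{phase coordinate}
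\[
 y=\phi_\eps(\eps x,\eps t)/\eps,\qquad Y=\eps y,
\]
without renaming functions. The change of variables preserves $\cG$, and the $H^r$ norms in $x$ and $y$ are uniformly equivalent. A function $W\in\cG$ is identified with $W(\eps y,\eps t,y)$. We write $\Lambda_x^s$, $\Lambda^s_y$, $(\cdot,\cdot)_x$ and $(\cdot,\cdot)_y$ when the variable matters. In the phase coordinate, $\del_t-\cA$ becomes $\del_t-L^\eps$, where
\begin{equation}\label{eq:Leps}
 L^\eps=k_\eps\del_yH^\eps-k_\eps(\del_yc_\eps),\qquad H^\eps=\Lambda_x^s+c_\eps-a.
\end{equation}

\subsection{The mode filters}

Fix an even $\chi\in C_c^\infty(-\frac14,\frac14)$ with $0\le\chi\le1$ and $\chi=1$ near $0$, and let $\mu(\xi)=\chi(\xi)/(\im\xi+\chi(\xi))$. Put $U^\dagger=U'/\av{U'^2}$ and $\Theta^\dagger=\Theta/\av{\Theta^2}$. We split a function $v$ into a phase $\psi$ and a remainder $w$ by
\begin{equation}\label{eq:split}
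 \psi=\mu(D_y)(\Theta^\dagger v),\qquad w=v-\Theta\psi,\qquad \norm v_\eps^2=\norm w_{H^{s/2}}^2+\eps^2\norm\psi_{L^2}^2.
\end{equation}
Then $\eps\norm v_{H^{s/2}}\lesssim\norm v_\eps\lesssim\norm v_{H^{s/2}}$. The next lemma shows that $w$ also encodes $\del_y\psi$. Trading the phase for its derivative is a familiar device in the stability theory of wave trains~\cite{DSSS09,NR10,Rod18}.

\begin{lemma}\label{Lem:filter}
If $W\in\cG$ and $\av W=0$, then $\chi(D_y)(W\psi)$ and $\mu(D_y)(W\psi)$ are $\Ord(\eps^2\norm\psi_{L^2})$ in every $H^r$. In the same sense,
\begin{equation}\label{eq:kappa}
 \del_y\psi=\chi(D_y)(\Theta^\dagger w)+\Ord(\eps^2\norm\psi_{L^2}).
\end{equation}
\end{lemma}
\begin{proof}
Write $W=\sum_{j\ne0}W_j(\eps y)\ee^{\im jy}$. The functions $\hat\psi$, $\chi$ and $\mu$ are supported in $[-\frac14,\frac14]$, so only frequencies of $W_j(\eps\,\cdot)$ of modulus at least $\frac12$ contribute. That part of $W_j(\eps\,\cdot)$ is bounded by $C\eps^2\norm{W_j''}_{H^1}$, which is summable in $j$. For \eqref{eq:kappa}, insert $v=w+\Theta\psi$ in $(\del_y+\chi(D_y))\psi=\chi(D_y)(\Theta^\dagger v)$ and take $W=\Theta^\dagger\Theta-1$.
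\end{proof}

\subsection{Energy estimates}

We begin with the Hamiltonian form $\cH(v)=(H^\eps v,v)_x$.

\begin{lemma}\label{Lem:Ham}
If $\del_tv=\cA v+h$, then $\frac{\mathrm d}{\mathrm dt}\cH(v)=2(H^\eps v,h)_x+\Ord(\eps\norm v_{H^{s/2}}^2)$. Moreover, $[\del_t-\cA,\del_xH^\eps]=\Ord_{s+1}(\eps)$.
\end{lemma}
\begin{proof}
Let $d=(\del_t+a\del_x)c_\eps-(\del_t+c_\eps\del_x)a$. Since $\del_t+c_\eps\del_x$ annihilates $y$, the function $d$ is $\Ord(\eps)$ with all derivatives. Direct computation gives
\begin{gather*}
 \tfrac{\mathrm d}{\mathrm dt}\cH(v)=2(H^\eps v,h)_x+\bigl((d+[c_\eps,\del_x\Lambda^s])v,v\bigr)_x,\\
 [\del_t-\cA,\del_xH^\eps]=\del_x\circ\bigl(d+[c_\eps,\del_x\Lambda^s]\bigr).
\end{gather*}
Both claims follow from \eqref{eq:comm}.
\end{proof}

The central estimate is the following. It is proved in Section~\ref{sec:lin}.

\begin{proposition}\label{Prop:Q}
For small $\eps$ there is a time-dependent quadratic form $\cQ$ with $\norm v_\eps^2\lesssim\cQ(v)\lesssim\norm v_\eps^2$ such that smooth solutions of $\del_tv=\cA v+h$ satisfy
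\[
 \tfrac{\mathrm d}{\mathrm dt}\cQ(v)\lesssim\eps\norm v_\eps^2+\norm v_\eps\norm h_{H^{s/2}}.
\]
\end{proposition}

\section{Estimating the non-linearities}\label{sec:nonlin}

We now deduce \ref{A1} and \ref{A2} for
\[
 \cE(v)=\cH(\del_xH^\eps v)+C_1\eps^{-2}\cQ(v)
\]
with $C_1$ large. Expand the product $-H^\eps\del_xH^\eps\del_xH^\eps$. Its leading term is $\Lambda^{2\sigma}$, and all other terms have order at most $2\sigma-s$. Hence
\begin{equation}\label{eq:top}
 \cH(\del_xH^\eps v)=\bigl(((1-\del_x^2)^\sigma+\mathcal T)v,v\bigr)_x,
\end{equation}
where $\mathcal T$ is symmetric and of order $2\sigma-1$, uniformly in $\eps$. So \eqref{eq:top} is at least $\frac12\norm v_{H^\sigma}^2-C\norm v_{L^2}^2$. Since $\norm v_{L^2}\lesssim\eps^{-1}\norm v_\eps$, the form $\cE$ is equivalent to $\norm v_{H^\sigma}^2+\eps^{-2}\norm v_\eps^2$. This proves \ref{A1}.

For $\norm v_{H^\sigma}\le1$ we have $\norm{n(v)}_{H^\sigma}\lesssim\norm v_{H^\sigma}^2$, and thus $\abs{(\mathcal Tv,\del_xn(v))_x}\lesssim\norm v^3_{H^\sigma}$. Next,
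\[
 \del_xn(v)=\bigl(f'(\Psi+v)-a\bigr)\del_xv+\bigl(f'(\Psi+v)-a-f''(\Psi)v\bigr)\del_x\Psi.
\]
The second summand is $\Ord(\norm v_{H^\sigma}^2)$ in $H^\sigma$. For the first we use the Kato-Ponce commutator estimate~\cite{KP88} and integrate by parts. This gives $\abs{(v,\del_xn(v))_{H^\sigma}}\lesssim\norm v^3_{H^\sigma}$. Lemma~\ref{Lem:Ham}, applied to $\del_xH^\eps v$, and Proposition~\ref{Prop:Q} now yield
\begin{align*}
 \tfrac{\mathrm d}{\mathrm dt}\cH(\del_xH^\eps v)&\lesssim\eps\norm v_{H^\sigma}^2+\norm v_{H^\sigma}\bigl(\norm v_{H^\sigma}^2+\norm{\Res(\Psi)}_{H^\sigma}\bigr),\\
 \tfrac{\mathrm d}{\mathrm dt}\cQ(v)&\lesssim\eps\norm v_\eps^2+\norm v_\eps\bigl(\norm v_{H^\sigma}^2+\norm{\Res(\Psi)}_{H^\sigma}\bigr).
\end{align*}
This is \ref{A2}. Theorem~\ref{Thm:main} is thereby reduced to Propositions~\ref{Prop:approx} and~\ref{Prop:Q}.

\section{The fractional Laplacian in the phase coordinate}\label{sec:frac}

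\subsection{Approximation of the fractional Laplacian}

In this subsection $\phi_\eps$ may be any phase such that $k_\eps\in\cG$ has a uniform positive lower bound. We suppress $T$. For $s=2$ we have $\Lambda_x^2=-(k_\eps\del_y)^2$, and the assertions about $\Lambda_x^s$ in this section follow from the product rule. So let $s<2$. Changing variables in \eqref{eq:kernel} gives
\begin{equation}\label{eq:kernel:y}
 \begin{gathered}
 \Lambda_x^sv(y)=c_s\,P.V.\!\int_\R\frac{v(y)-v(y+z)}{\abs z^{1+s}}\,G(\eps y,\eps z)\dd z,\\
 G(Y,Z)=\frac1{k_\eps(Y+Z)}\Bigl(\int_0^1\frac{\mathrm d\tau}{k_\eps(Y+\tau Z)}\Bigr)^{-1-s}.
 \end{gathered}
\end{equation}
Here $G(Y,0)=k_\eps(Y)^s$. All derivatives of $G$ are bounded, and those of positive order lie in $L^2_Y$ uniformly in $Z$.

The interval $\abs z<\delta$ corresponds to $-\delta_-<x'-x<\delta_+$, where $\delta_\pm=\delta/k_\eps\pm\gamma\delta^2+\Ord(\delta^3)$ for some $\gamma$. Hence the two principal values agree. Moreover,
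\[
 \int_{\abs z>\delta}\frac{G(Y,\eps z)-G(Y,0)}{\abs z^{1+s}}\dd z=\frac{\delta_+^{-s}+\delta_-^{-s}-2k_\eps^s\delta^{-s}}s=\Ord(\delta^{2-s}).
\]
We can therefore rewrite \eqref{eq:kernel:y} as
\begin{equation}\label{eq:exact}
 \Lambda_x^sv(y)=\Lambda_z^s\bigl[G(\eps y,\eps z)v(y+z)\bigr]\big|_{z=0}.
\end{equation}
In this formula the harmonics have constant frequency, so the Taylor expansion of~\cite{KT24} applies.

\begin{lemma}\label{Lem:local}
Let $W\in\cG$ with $\av W=0$, and let $N\ge2$. Then, in every $H^r(\R)$,
\[
 \Lambda_x^sW=\sum_{n=0}^N\eps^n\Lambda_n[k_\eps]W+\Ord(\eps^{N+1/2}).
\]
Each $\Lambda_n[k]$ is a differential operator in $X$ and a Fourier multiplier of finite order in $\theta$. Its coefficients are products of real powers of $k$ and derivatives of $k$, and each term contains $n$ derivatives in $X$ in total. In particular,
\begin{equation}\label{eq:Lambda1}
 \Lambda_0[k]=k^s\Lambda_\theta^s,\qquad \Lambda_1[k]=s\Lambda_\theta^s\del_\theta^{-1}\bigl(k^{s-1}\del_X+\tfrac{s-1}2k^{s-2}(\del_Xk)\bigr).
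\end{equation}
\end{lemma}
\begin{proof}
Let $W=\sum_{j\ne0}W_j(Y)\ee^{\im j\theta}$ and $b_j(Y,Z)=G(Y,Z)W_j(Y+Z)$. By \eqref{eq:exact}, the $j$-th harmonic is mapped to $\ee^{\im jy}\abs j^s\,\bigl(\abs{1+\eps D_Z/j}^sb_j\bigr)(\eps y,0)$. Write
\[
 \abs{1+\eta}^s=\sum_{n=0}^N\binom sn\eta^n+\eta^{N+1}\mathfrak r(\eta).
\]
The function $\mathfrak r$ is $C^1$, and $\mathfrak r$ and $\mathfrak r'$ are $\Ord(\abs\eta^{-1})$ at infinity. So $\mathfrak r\in H^1(\R)$, and $\mathfrak r(\eps D_Z/j)$ is a convolution whose kernel has a finite $L^1$ norm independent of $\eps$ and $j$. The resulting operator identity extends from Schwartz functions to $b_j$ by dominated convergence. By Minkowski's inequality, the remainder is bounded in $H^r_Y$ by
\[
 C\abs j^s\eps^{N+1}\sup_Z\norm{\del_Z^{N+1}b_j(\cdot,Z)}_{H^r},
\]
which decays rapidly in $j$. Substituting $Y=\eps y$ costs a factor $\eps^{-1/2}$. The $n$-th Taylor term is $\binom sn\Lambda_\theta^s\del_\theta^{-n}\del_Z^n[G(Y,Z)W(Y+Z,\theta)]_{Z=0}$. It has the stated form because $\del_Y=k_\eps^{-1}\del_X$. Finally, $\del_ZG(Y,0)=\frac{s-1}2k_\eps^{s-2}\del_Xk_\eps$ gives \eqref{eq:Lambda1}.
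\end{proof}

On general functions we only need the leading order.

\begin{lemma}\label{Lem:leading}
We have $\Lambda_x^s=k_\eps^s\Lambda_y^s+\Ord_s(\eps)$.
\end{lemma}
\begin{proof}
The function $G(Y,Z)-G(Y,0)$ and its $Y$-derivatives are $\Ord(\abs Z)$. For integers $r\ge0$, \eqref{eq:kernel:y} therefore gives
\[
 \norm{(\Lambda_x^s-k_\eps^s\Lambda_y^s)v}_{H^r}\lesssim\eps\int_\R\abs z^{-s}\norm{v-v(\cdot+z)}_{H^r}\dd z\lesssim\eps\norm v_{H^{r+1}},
\]
since $1<s<2$. The operator $k_\eps^{-1}\Lambda_x^s$ is symmetric in $L^2(\mathrm dy)$, and by \eqref{eq:comm} so is $k_\eps^{s-1}\Lambda_y^s$ up to $\Ord_s(\eps)$. Duality and interpolation give the claim for all $r$.
\end{proof}

\subsection{Slowly varying periodic operators}

A $2\pi$-periodic operator $S$ on $\R$ has Bloch fibres $S_\xi$, defined by $S(\ee^{\im\xi y}V)=\ee^{\im\xi y}S_\xi V$ for $V$ on $\T$. They satisfy $S_{\xi+1}=\ee^{-\im\theta}S_\xi\ee^{\im\theta}$. Let $\cS^m$ be the set of families $S(p)$, defined for $p$ near $\cK$, whose fibres are smooth in $p$ with values in the Lipschitz maps from $\xi\in[-1,1]$ to the bounded operators $H^{r+m}(\T)\to H^r(\T)$, for every $r\in\R$. Let $\cS^{-\infty}=\bigcap_m\cS^m$. For example, $H\in\cS^s$ and $L\in\cS^{s+1}$. We define
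\[
 (\Op(S)w)(y)=(S(p')w)(y)\big|_{p'=p(\eps y,\eps t)}.
\]

\begin{lemma}\label{Lem:calculus}
Let $S\in\cS^m$ and $S'\in\cS^{m'}$. Then $\Op(S)$ has order $m$ uniformly in $\eps$, $\del_t\Op(S)=\Ord_m(\eps)$, and
\[
 \Op(S)\Op(S')=\Op(SS')+\Ord_{m+m'}(\eps),\qquad \Op(S)^*=\Op(S^*)+\Ord_m(\eps).
\]
If $S\in\cS^s$ is symmetric and $(S_\xi V,V)\gtrsim\norm V_{H^{s/2}}^2$ for $\abs\xi\le\frac12$, then $\re(\Op(S)w,w)_y\gtrsim\norm w_{H^{s/2}}^2$ for small $\eps$.
\end{lemma}
\begin{proof}
Cut off in $p$ and expand in a Fourier series on a large cube, $S(p)=\sum_ne_n(p)S_n$. The seminorms of $S_n$ decay rapidly, and $\Op(S)=\sum_ne_n(p(\eps y,\eps t))S_n$. This proves the first two claims. The operator $\ee^{-\im\eta y}S_n\ee^{\im\eta y}$ has fibres $S_{n,\xi+\eta}$, so \eqref{eq:comm} applies to $S_n$. Thus $[S_n,e_l(p(\eps\,\cdot))]=\Ord_m(\eps)$, with constants that decay rapidly in $n$ and grow polynomially in $l$. Summation gives the two formulas.

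For the last claim let $J=(1-\del_y^2)^{-s/4}$, so that $JSJ\ge2\gamma$ for some $\gamma>0$. By the holomorphic functional calculus, the fibres of $S_1=(JSJ-\gamma)^{1/2}$ are smooth in $p$ and Lipschitz in $\xi$ as operators on $L^2$. The preceding argument, used in $L^2$ only, gives $J\Op(S)J=\gamma+\Op(S_1)^*\Op(S_1)+\Ord(\eps)$.
\end{proof}

We return to the functions of Proposition~\ref{Prop:approx}. By Lemmas~\ref{Lem:leading} and~\ref{Lem:calculus},
\begin{equation}\label{eq:freeze}
 H^\eps=\Op(H)+\Ord_s(\eps),\qquad L^\eps=\Op(L)+\Ord_{s+1}(\eps).
\end{equation}
This is too rough for the phase, because $\psi$ may be of size $\eps^{-1}\norm v_\eps$. We need an error that involves only $\del_y\psi$. Since $\av{U'}=0$, the function $H_\xi U'$ is smooth in $\xi\in(-1,1)$, and it vanishes at $\xi=0$. Let $\chi_1\in C_c^\infty(-\frac12,\frac12)$ equal $1$ on $[-\frac14,\frac14]$, and define $\Gamma\in\cS^{-\infty}$ by
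\[
 \Gamma_\xi V=\chi_1(\xi)(\im\xi)^{-1}\av V\,H_\xi U',\qquad\abs\xi\le\tfrac12.
\]
For $\psi$ as in \eqref{eq:split} we then have $\Gamma\del_y\psi=H(\psi U')=k^s[\Lambda_y^s,\psi]U'$.

\begin{lemma}\label{Lem:phase}
In every $H^r$ we have $[L^\eps,\psi]\Theta=\Op(k\del_y\Gamma)\del_y\psi+\Ord(\eps\norm{\del_y\psi}_{L^2})$.
\end{lemma}
\begin{proof}
By \eqref{eq:Leps}, $[L^\eps,\psi]\Theta=k_\eps\del_y([\Lambda_x^s,\psi]\Theta)+k_\eps(\del_y\psi)H^\eps\Theta$. Lemma~\ref{Lem:local} and $H_0U'=0$ show that $H^\eps\Theta=\Ord(\eps)$ uniformly, with all derivatives. It remains to estimate
\[
 [\Lambda_x^s,\psi]\Theta-\Op(\Gamma)\del_y\psi=c_s\,P.V.\!\int_\R\frac{\psi(y)-\psi(y+z)}{\abs z^{1+s}}\,(\del_\theta b_0+\del_\theta b_1)(\eps y,\eps z,y+z)\dd z,
\]
where
\[
 b_0=k_\eps^sU_\eps(Y,\theta)-k^sU(\theta;p(Y)),\qquad b_1=G(Y,Z)U_\eps(Y+Z,\theta)-G(Y,0)U_\eps(Y,\theta).
\]
Put $\kappa=\norm{\del_y\psi}_{L^2}$. Since $\psi$ is band-limited, $\norm{\del_y\psi}_{H^r}\lesssim\kappa$ and $\norm{\psi-\psi(\cdot+z)}_{H^r}\lesssim\abs z\kappa$.

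The function $b_0$ is $\Ord(\eps)$ with all derivatives. It contributes $\Ord(\eps\kappa)$, by symmetrising in $z$ for $\abs z<1$ and by the integrability of $\abs z^{-s}$ for $\abs z>1$.

The function $b_1$ and its $(Y,\theta)$-derivatives are $\Ord(\eps\abs z)$, which settles the region $\abs z<1$. For $\abs z>1$ we use the oscillation and write
\[
 \del_\theta b_1=\tfrac{\mathrm d}{\mathrm dz}\bigl[b_1(\eps y,\eps z,y+z)\bigr]-\eps\del_Zb_1.
\]
The second term contributes $\Ord(\eps\kappa)$. In the first we integrate by parts. The boundary terms are $\Ord(\eps\kappa)$. The $z$-derivative of $(\psi(y)-\psi(y+z))\abs z^{-1-s}$ has $H^r_y$ norm $\Ord(\kappa\abs z^{-1-s})$. So the remaining integral is at most $C\eps\kappa\int_{\abs z>1}\abs z^{-s}\dd z$.
\end{proof}

\section{The linearised operator}\label{sec:lin}

For a fixed wave train, the map $v\mapsto w$ in \eqref{eq:split} is $K=1-U'\mu(D)U^\dagger$. With $\Pi V=\av{U^\dagger V}U'$ and $\abs\xi\le\frac12$, we have
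\[
 K_\xi=1-\mu(\xi)\Pi,\qquad K_\xi^{-1}=1+\frac{\chi(\xi)}{\im\xi}\Pi\quad(\xi\ne0).
\]
We set $\tL_\xi=K_\xi L_\xi K_\xi^{-1}$ and $\tH_\xi=(K_\xi^{-1})^*H_\xi K_\xi^{-1}$. Expanding the symbol gives
\begin{equation}\label{eq:HU}
 (\im\xi)^{-1}H_\xi U'=sk^s\Lambda^sU+\im\xi\tfrac{s(s-1)}2k^s\del_\theta^{-1}\Lambda^sU+\Ord(\xi^2),
\end{equation}
so $(H_\xi U',U')=\Ord(\xi^2)$. Hence both families extend to $\xi=0$, and
\begin{equation}\label{eq:tilde}
 \begin{gathered}
 \tL=K\bigl(L+k\del_y\Gamma\chi(D)U^\dagger\bigr),\qquad \tH\tL+\tL^*\tH=0,\\
 B:=\tL-L\in\cS^{-\infty},\qquad \tH-H\in\cS^{-\infty}.
 \end{gathered}
\end{equation}
The only term of $\tL_\xi$ that is not smooth at $\xi=0$ is $\im k^{s+1}\xi\abs\xi^s\av\cdot$. We regard $\tL_\xi$ as a smooth function of $(\xi,\tau,p)$, evaluated at $\tau=\abs\xi^s$. It is independent of $\tau$ when $\xi=0$.

\subsection{The critical modes}

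The link between small eigenvalues and Whitham's characteristic speeds is well known~\cite{JZ10,BNR14,CMP22}. We need it in the following form.

\begin{lemma}\label{Lem:critical}
Assume \ref{S1}.
\begin{enumerate}[label=\roman*)]
 \item Zero is a semisimple triple eigenvalue of $\tL_0$. For $(\xi,\lambda)\ne(0,0)$, the map $K_\xi$ is an isomorphism between the generalised $\lambda$-eigenspaces of $L_\xi$ and $\tL_\xi$, and it carries the form $H_\xi$ to $\tH_\xi$.
 \item For small $\xi$, the restriction of $\tL_\xi$ to the spectral subspace of the three small eigenvalues has a matrix $\im\xi\mathcal N$. The basis and $\mathcal N$ are smooth in $(\xi,\tau,p)$, and $\mathcal N(0,0,p)=-k(A-c)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\dot p\in\mathbb C^3$ let a dot denote the derivative in the direction $\dot p$. Define
\[
 v_\xi\dot p=\dot U+\frac{\dot k}{\im k\xi}U',\qquad m_\xi V=\bigl(\im k\xi\av{U^\dagger V},\av V,\av{UV}\bigr).
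\]
Since $\dot U$ is even, $\Pi\dot U=0$ and $m_\xi v_\xi=I$. The maps $\tilde v_\xi=K_\xi v_\xi$ and $\tilde m_\xi=m_\xi K_\xi^{-1}$ are smooth near $\xi=0$, because
\[
 \tilde v_\xi\dot p=\dot U+\frac{\dot k\,U'}{k(1+\im\xi)},\qquad \tilde m_\xi V=\bigl(k(1+\im\xi)\av{U^\dagger V},\av V,\av{UV}\bigr).
\]
Differentiating \eqref{eq:profile} gives
\begin{equation}\label{eq:dprofile}
 H_0\dot U+sk^{s-1}\dot k\Lambda^sU=\dot b-\dot cU.
\end{equation}
Together with \eqref{eq:HU} this yields
\begin{equation}\label{eq:Hv}
 H_\xi v_\xi\dot p=\dot b-\dot cU+\im\xi sk^s\del_\theta^{-1}\Lambda^s\Bigl(\dot U+\frac{s-1}2\frac{\dot k}kU\Bigr)+o(\xi).
\end{equation}
Thus $L_\xi v_\xi\dot p\to-k\dot cU'$ as $\xi\to0$, and so $\tL_0\tilde v_0=0$.

The space $L^2(\T)$ is the direct sum of $\operatorname{ran}\tilde v_0$ and $\ker\tilde m_0=\cZ\cap\ker\Pi$. The second summand is invariant under $\tL_0$. On it, $\tL_0=(1-\Pi)L_0$ and the forms $\tH_0$ and $H_0$ agree. Hence $K_0=1-\Pi$ identifies $L_0$ and $H_0$ on $\cZ/\operatorname{span}\{U'\}$ with $\tL_0$ and $\tH_0$ on $\ker\tilde m_0$. By \ref{S1} this operator is injective. The generalised eigenspaces of $L_0$ for $\lambda\ne0$ lie in $\cZ$, so i) follows for $\xi=0$. For $\xi\neq0$ it holds by definition.

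Let $E_\xi$ be the Riesz projection for the small eigenvalues, and use the basis $E_\xi\tilde v_\xi$. By i), the matrix of $\tL_\xi$ vanishes at $\xi=0$ for all $(\tau,p)$. So it equals $\im\xi\mathcal N$ with $\mathcal N$ smooth. Both $\tilde m_\xi\tL_\xi$ and $E_\xi\tilde v_\xi-\tilde v_\xi$ are $\Ord(\xi)$. Therefore $\im\xi\mathcal N=m_\xi L_\xi v_\xi+\Ord(\xi^2)$. With $J=k^s\av{U\Lambda^sU}$, formula \eqref{eq:Hv} gives
\[
 k^{-1}\mathcal N(0,0,p)\dot p=\Bigl(-k\dot c,\ \ \dot b-M\dot c,\ \ M\dot b-2P\dot c+\frac s2\dot J-\frac s2\frac{\dot k}kJ\Bigr).
\]
The first entry is $c\dot k-\dot F_1$. The second is $c\dot M-\dot F_2$, since $b=cM-F_2$. Multiplying \eqref{eq:dprofile} by $U$ and averaging, we find
\[
 M\dot b-2P\dot c=c\dot P-\av{g'(U)\dot U}+\frac12\dot J+\frac s2\frac{\dot k}kJ.
\]
So the third entry is $c\dot P-\dot F_3$.
\end{proof}

\subsection{The symmetriser}

The next lemma shows that all modes of negative energy have bounded eigenvalues.

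\begin{lemma}\label{Lem:high}
Let $\rho$ be large, with $\operatorname{dist}(\pm\rho,\xi+\Z)\ge\frac14$. Then the circle $\abs\lambda=(k\rho)^{s+1}$ lies in the resolvent set of $\tL_\xi$, and $(\tH_\xi V,V)\gtrsim\norm V_{H^{s/2}}^2$ on the kernel of the corresponding Riesz projection $E$. The same holds for $L_\xi$ and $H_\xi$. The threshold for $\rho$ is uniform for $\abs\xi\le\frac12$ and locally uniform in the wave.
\end{lemma}
\begin{proof}
Both operators differ from $L^0=\im k^{s+1}(D+\xi)\abs{D+\xi}^s$ by an operator of order one. On the circle, the resolvent of $L^0$ is $\Ord((\rho^s+\abs{\re\lambda})^{-1})$ on $H^r$, and $\Ord(\rho(\rho^s+\abs{\re\lambda})^{-1})$ from $H^r$ to $H^{r+1}$. As $s>1$, the Neumann series converges. If $E^0$ is the projection onto $\abs{D+\xi}<\rho$, then
\[
 \norm{E-E^0}_{H^{s/2}\to H^{s/2}}\lesssim\oint\frac{\rho\,\abs{\mathrm d\lambda}}{(\rho^s+\abs{\re\lambda})^2}\lesssim\rho^{1-s}.
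\]
So $EV=0$ implies $\norm V_{L^2}\lesssim(\rho^{1-s}+\rho^{-s/2})\norm V_{H^{s/2}}$. Both forms are bounded below by $C^{-1}\norm V_{H^{s/2}}^2-C\norm V^2_{L^2}$, and the claim follows.
\end{proof}

\begin{proposition}\label{Prop:sym}
There is a symmetric $R\in\cS^{-\infty}$ such that $S=k^{-1}H+R$ satisfies
\[
 S\tL+\tL^*S=0,\qquad (S_\xi V,V)\gtrsim\norm V_{H^{s/2}}^2\quad\text{for }\abs\xi\le\tfrac12.
\]
\end{proposition}
\begin{proof}
These properties are preserved by convex combinations. By a partition of unity in $(\xi,p)$, with $\xi$ taken modulo $1$, it suffices to construct $S$ near one point $(\xi_0,p_0)$. Take the circle of Lemma~\ref{Lem:high} at that point. Then $E=\sum_jE_j$ nearby, where the $E_j$ are the Riesz projections for small circles around the enclosed eigenvalues of $\tL_{\xi_0}(p_0)$.

If $\xi_0=0$, we split the projection for the eigenvalue $0$ further, using the three eigenprojections of $\mathcal N$. These are smooth in $(\xi,\tau,p)$ by Lemma~\ref{Lem:critical} and \ref{S2}. All $E_j$ then commute with $\tL_\xi$, and they are smooth in $p$ and Lipschitz in $\xi$. This holds as operators between any two Sobolev spaces, since the resolvent gains $s+1$ derivatives and $E_j=E_j^n$.

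By \ref{S3} and Lemma~\ref{Lem:critical}, each $E_j$ is of one of two types. If it has rank one, then $\tL_\xi$ acts on its range as a purely imaginary number, and we set $S_j=E_j^*E_j$. Otherwise $\pm\tH_\xi$ is positive definite on its range near $(\xi_0,p_0)$, and we set $S_j=\pm E_j^*\tH_\xi E_j$. Now put
\[
 S_\xi=k^{-1}(1-E)^*\tH_\xi(1-E)+\sum_jS_j.
\]
By \eqref{eq:tilde}, every summand satisfies the required identity, and $S_\xi-k^{-1}H_\xi$ is smoothing. The summands control $\norm{(1-E)V}_{H^{s/2}}^2$ and $\norm{E_jV}_{H^{s/2}}^2$ respectively, which gives coercivity.
\end{proof}

\subsection{The energy}

\begin{proof}[Proof of Proposition~\ref{Prop:Q}]
We work in the phase coordinate and define
\[
 \cQ(v)=\cH(w)+\re(\Op(R)w,w)_y+\eps^2\norm\psi_{L^2(\mathrm dy)}^2.
\]
Since $\cH(w)=(k_\eps^{-1}H^\eps w,w)_y$, the equivalence with $\norm v_\eps^2$ follows from \eqref{eq:freeze}, Proposition~\ref{Prop:sym} and Lemma~\ref{Lem:calculus}.

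Next we derive the equation for $w$. The remainders are estimated in every $H^r$. Let $\Phi=L^\eps w+[L^\eps,\psi]\Theta+h$. By Proposition~\ref{Prop:approx},
\[
 \del_tv=\Phi+\psi L^\eps\Theta=\Phi+\psi\del_t\Theta+\Ord(\eps\norm v_\eps).
\]
Differentiating \eqref{eq:split} then gives
\[
 \del_t\psi=\mu(D_y)\bigl(\Theta^\dagger\Phi+w\,\del_t\Theta^\dagger+\psi\,\del_t(\Theta^\dagger\Theta)\bigr)+\Ord(\eps\norm v_\eps)=\mu(D_y)(\Theta^\dagger\Phi)+\Ord(\eps\norm v_\eps).
\]
Here we used $\del_t\Theta^\dagger=\Ord(\eps)$, and Lemma~\ref{Lem:filter} together with $\av{\del_t(\Theta^\dagger\Theta)}=0$. With $K^\eps=1-\Theta\mu(D_y)\Theta^\dagger$, it follows that $\del_tw=K^\eps\Phi+\Ord(\eps\norm v_\eps)$. By Lemma~\ref{Lem:phase} and \eqref{eq:kappa},
\[
 \Phi=L^\eps w+\Op\bigl(k\del_y\Gamma\chi(D)U^\dagger\bigr)w+h+\Ord(\eps\norm v_\eps).
\]
The operator $K^\eps-1$ is smoothing. Hence \eqref{eq:freeze}, \eqref{eq:tilde} and Lemma~\ref{Lem:calculus} yield
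\begin{equation}\label{eq:w}
 \del_tw=L^\eps w+\Op(B)w+K^\eps h+\Ord(\eps\norm v_\eps),\qquad\norm{\del_t\psi}_{L^2}\lesssim\norm v_\eps+\norm h_{L^2}.
\end{equation}

The second estimate bounds the derivative of $\eps^2\norm\psi_{L^2}^2$ as required. For $\cH(w)$ we apply Lemma~\ref{Lem:Ham} to \eqref{eq:w}. All remaining terms that are quadratic in $w$ contain one of the smoothing factors $B$ and $R$. So \eqref{eq:freeze} and Lemma~\ref{Lem:calculus} apply to them without loss of derivatives, and
\[
 \tfrac{\mathrm d}{\mathrm dt}\cQ(v)=\re\Bigl(\Op\bigl(k^{-1}(HB+B^*H)+R\tL+\tL^*R\bigr)w,w\Bigr)_y+\Ord\bigl(\eps\norm v_\eps^2+\norm v_\eps\norm h_{H^{s/2}}\bigr).
\]
Because $HL+L^*H=0$, the operator inside $\Op$ equals $S\tL+\tL^*S=0$.
\end{proof}

\section{The residuum}\label{sec:res}

\subsection{Computing the residuum}

We prove Proposition~\ref{Prop:approx} by a two-scale expansion, cf.~\cite{NR10}. From Section~\ref{sec:frac} we use only Lemma~\ref{Lem:local}, which handles the non-zero harmonics. On the zero mode, scaling gives exactly
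\[
 \Lambda_x^s[W(\eps x)]=\eps(\cB W)(\eps x),\qquad \cB=\eps^{s-1}\Lambda_X^s.
\]
Since $s>1$, the operator $\cB$ maps $\cG$ to $\cG_0$ uniformly in $\eps$. We do not expand it, and we count it as a term of order $\eps^0$. Let $\Lambda_n$ act on the mean-free part of a function. Then $-\Res(\Psi)$ is represented by the formal series
\[
 \cR=\eps\del_TU_\eps-\omega_\eps\del_\theta U_\eps+(k_\eps\del_\theta+\eps\del_X)\Bigl(f(U_\eps)-\sum_{n\ge0}\eps^n\Lambda_n[k_\eps]U_\eps-\eps\cB\av{U_\eps}\Bigr).
\]
For arbitrary $U_\eps$, $k_\eps$ and $\omega_\eps$, formula \eqref{eq:Lambda1} gives
\begin{equation}\label{eq:averages}
 \begin{aligned}
 \av\cR&=\eps\bigl(\del_T\av{U_\eps}+\del_X\av{f(U_\eps)}\bigr)+\eps^2(\cdots),\\
 \av{U_\eps\cR}&=\eps\Bigl(\del_T\av{\tfrac12U_\eps^2}+\del_X\bigl(\av{g(U_\eps)}-\tfrac{s+1}2k_\eps^s\av{U_\eps\Lambda_\theta^sU_\eps}\bigr)\Bigr)+\eps^2(\cdots).
 \end{aligned}
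\end{equation}
We put $\cW=(\del_Tk_\eps+\del_X\omega_\eps,\ \eps^{-1}\av\cR,\ \eps^{-1}\av{U_\eps\cR})$ and make the ansatz
\[
 p_\eps=p+\sum_{n=1}^N\eps^np_n,\qquad U_\eps=U(\cdot\,;p_\eps)+\sum_{n=1}^N\eps^nV_n,\qquad\omega_\eps=\omega(p_\eps)+\sum_{n=1}^N\eps^n\nu_n.
\]
Here $k_\eps$ is the first component of $p_\eps$. Let $\cR_n$ and $\cW_n$ be the coefficients of $\eps^n$. Then $\cR_0=0$ by \eqref{eq:profile}, and $\cW_0=0$ by \eqref{eq:Whitham}.

Suppose that $(p_m,V_m,\nu_m)\in\cG_0$ have been found for $1\le m<n$, with $\cR_m=0$ and $\cW_m=0$. Since $U(\cdot\,;p_\eps)$ solves \eqref{eq:profile} identically, $p_n$ does not occur in $\cR_n$, and
\[
 \cR_n=G_n-L_0V_n-\nu_nU'
\]
with $G_n$ known. Every term of $G_n$ contains a corrector or a derivative of $p$, so $G_n\in\cG_0$. The equation $\cW_{n-1}=0$ gives $\av{\cR_n}=\av{U\cR_n}=0$, which means $G_n\in\cZ$. On $\cZ$ the operator $L_0+\Pi$ has index zero and is injective by \ref{S1}. Its inverse depends smoothly on $p$. Thus
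\[
 V_n=(L_0+\Pi)^{-1}G_n,\qquad\nu_n=\av{U^\dagger V_n}
\]
lie in $\cG_0$ and give $\cR_n=0$. By \eqref{eq:averages}, the equation $\cW_n=0$ now reads
\[
 \del_Tp_n+\del_X(A(p)p_n)=\text{a known element of }\cG_0.
\]
This linear system is strictly hyperbolic by \ref{S2}. It has a solution $p_n\in\cG_0$ on the whole interval $[0,T_*]$ with $p_n|_{T=0}=0$. This completes the induction.

\subsection{Estimating the residuum}

Replace $\omega_\eps$ by its Taylor polynomial of degree $N$ in $\eps$. Then $\del_Tk_\eps+\del_X\omega_\eps=0$ holds exactly. Hence
\[
 \vartheta_\eps=-\eps^{-1}\int_0^T(\omega_\eps-\omega(p))\dd T'\in\cG_0
\]
defines a phase $\phi_\eps=\phi+\eps\vartheta_\eps$ with $\del_X\phi_\eps=k_\eps$ and $\del_T\phi_\eps=-\omega_\eps$. Truncate the sum in $\cR$ at $n=N$. Taylor's formula gives $\eps^{-N-1}\cR\in\cG_0$. An element of $\cG_0$, evaluated at $(\eps x,\eps t,\phi_\eps/\eps)$, is $\Ord(\eps^{-1/2})$ in every $H^r$. Together with Lemma~\ref{Lem:local}, this gives $\norm{\Res(\Psi)}_{H^r}\lesssim\eps^{N+1/2}$.

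Likewise, Lemma~\ref{Lem:local} for $W=\del_\theta U_\eps$ shows that $\del_t\Theta-\cA\Theta$ equals $\del_\theta\cR$ up to $\Ord(\eps^{N+1/2})$. So it obeys the same bound. This proves Proposition~\ref{Prop:approx}, and with it Theorem~\ref{Thm:main}.\qed

\section{Stable wave trains}\label{sec:examples}

It remains to prove Theorem~\ref{Thm:examples}. Since $U$ is even, $\im L_\xi$ is a real matrix in the Fourier basis. The spectrum of $L_\xi$ is therefore symmetric about the imaginary axis, and a simple imaginary eigenvalue stays simple and imaginary under perturbation. A definite eigenvalue splits into definite ones, and all large eigenvalues are definite by Lemma~\ref{Lem:high}. By compactness in $\xi$, condition \ref{S3} thus persists under small changes of $(f,U,k,c)$, except possibly for the three eigenvalues near $(\xi,\lambda)=(0,0)$.

If \ref{S1} and \ref{S2} hold, Lemma~\ref{Lem:critical} shows that these three eigenvalues remain simple for small $\xi\ne0$, with separated values of $\lambda/(\im\xi)$. By the symmetry they remain imaginary. Hence \emph{stability is an open condition}.

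\subsection{Small waves}

For power non-linearities, spectral stability of small waves is due to~\cite{HK08,Joh13}, and we follow the same route. All expansions below are locally uniform in $(k,M)$, and derivatives of $f$ are taken at $M$. Bifurcation from a simple eigenvalue, at fixed mean, gives the smooth family
\begin{gather*}
 U=M+\alpha\cos\theta+\frac{f''\alpha^2\cos2\theta}{4k^s(2^s-1)}+\Ord(\alpha^3),\\
 c=f'-k^s+c_2\alpha^2+\Ord(\alpha^4),\qquad c_2=\frac{f''^2}{8k^s(2^s-1)}+\frac{f'''}8.
\end{gather*}
Changing the sign of $\alpha$ shifts $U$ by half a period. Inequality \eqref{eq:BF} says that $\Delta_0=f''^2-4(s+1)k^sc_2$ is positive. For $f=u^2$ it reduces to $2^{s+1}>s+3$, which holds for $s>1$.

\paragraph*{Condition \ref{S1}.}
The space $\cZ=\{1,(U-M)/\alpha\}^\perp$ extends continuously to $\alpha=0$. There the compression of $H_0$ to $\cZ$ has the one-dimensional kernel spanned by $\sin\theta$. So its kernel is spanned by $U'$ for small $\alpha\neq0$.

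\paragraph*{Condition \ref{S2}.}
Let $I=P-M^2/2=\alpha^2/4+\Ord(\alpha^4)$ and $c_g=f'-(s+1)k^s$. Then
\[
 F=\bigl(kf'-k^{s+1}+4kc_2I,\ \ f+f''I,\ \ g+(c_g+Mf'')I\bigr)+\Ord(I^2).
\]
In the variables $(k,M,I)$, the matrix $A-c_g$ is
\[
 \begin{pmatrix}0&kf''&4kc_2\\0&(s+1)k^s&f''\\0&0&0\end{pmatrix}+\Ord(I),
\]
and its $(3,1)$ entry is $-s(s+1)k^{s-1}I+\Ord(I^2)$. Its determinant is therefore $-s(s+1)k^s\Delta_0I+\Ord(I^2)$. One eigenvalue is $(s+1)k^s+\Ord(I)$. The other two have sum $\Ord(I)$, so the square of their difference is $s\Delta_0\alpha^2+\Ord(\alpha^4)>0$.

\paragraph*{Condition \ref{S3}.}
At $\alpha=0$ the eigenvalues are $\im k^{s+1}\eta(\abs\eta^s-1)$ with $\eta\in\xi+\Z$, and the energy has the sign of $\abs\eta-1$. Up to symmetry, a collision of opposite signs at a non-zero eigenvalue would involve $\eta=-1+\xi'$ and $\eta'\ge1+\xi'$ with $\xi'\in(0,1)$. It is excluded by $(1+\xi')^{s+1}+(1-\xi')^{s+1}>2$. So all eigenvalues with $(\xi,\lambda)\ne(0,0)$ are definite, and only the three critical ones remain.

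The projection $\Pi$ extends smoothly to $\alpha=0$. Hence so do $\tL_\xi$ and its Riesz projection near $(0,0)$. In a smooth basis the reduced matrix vanishes at $\xi=0$ for $\alpha\ne0$, and thus also for $\alpha=0$. So it equals $\im\xi\mathcal N$ with $\mathcal N$ smooth in $(\xi,\tau,\alpha)$. At $\alpha=0$, the eigenvalues of $\mathcal N$ are $k^{s+1}(\tau-1)$ and two real numbers $sk^{s+1}+\Ord(\xi)$. Let $\Delta(\xi,\tau,\alpha)$ be the squared difference of the two eigenvalues near $sk^{s+1}$. This function is smooth, real, even in $\alpha$, and non-negative at $\alpha=0$. Therefore
\[
 \Delta(\xi,\tau,\alpha)=\Delta(\xi,\tau,0)+\alpha^2\Delta_1(\xi,\tau,\alpha)\ge\alpha^2\Delta_1(\xi,\tau,\alpha)
\]
with $\Delta_1$ continuous. Lemma~\ref{Lem:critical} and the previous paragraph give $\Delta_1(0,0,0)=k^2s\Delta_0>0$. So the critical eigenvalues are simple and imaginary for all small non-zero $\xi$ and $\alpha$. This proves Theorem~\ref{Thm:examples}~i).

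\subsection{Cnoidal waves}

By openness, it suffices for Theorem~\ref{Thm:examples}~ii) to treat $f=3u^2$. Spectral stability is due to~\cite{BD09} and strict hyperbolicity to~\cite{Lev88}; see~\cite{Rod18} for a detailed study of the spectrum. We need the multiplicities as well, and we derive all three conditions from the squared eigenfunctions used in~\cite{BD09}.

After a Galilean transformation, $c=0$ and the wave is $-2q(x)$, where
\[
 q'^2=Q(q)=4(q-e_1)(q-e_2)(q-e_3),\qquad e_3<e_2<e_1,\quad e_1+e_2+e_3=0.
\]
The function $q$ oscillates in $[e_3,e_2]$, with minimal period $\ell=2\pi/k$ and mean $\bar q$. The eigenvalue equation is $\lambda v=(12qv-v'')'$.

We recall Hermite's solution of Lam\'e's equation $w''=(2q+\zeta)w$, see~\cite[Chapter 23]{WW27}. To each point of the curve $\nu^2=Q(\zeta)$ belongs a Floquet solution with $w'/w=(q'-\nu)/(2(q-\zeta))$. The square $\rho$ of its multiplier is holomorphic on the curve, equals $1$ at $\zeta=e_j$, and satisfies
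\begin{equation}\label{eq:rho}
 \mathrm d\log\rho=2\ell(\zeta-\bar q)\,\mathrm d\zeta/\nu.
\end{equation}
Moreover, $\abs\rho=1$ exactly for $\zeta\in(-\infty,e_3]\cup[e_2,e_1]$, and $\arg\rho$ changes by $2\pi$ along $[e_2,e_1]$.

The function $z=w^2$ satisfies $z'''=4(2q+\zeta)z'+4q'z$, and hence $z'''-12qz'=4\nu z$. So $v=z'$ solves the eigenvalue equation with $\lambda=-4\nu$. For given $\lambda$, the three roots $\zeta_j$ of $Q(\zeta)=\nu^2$ give three multipliers $\rho_j$. They are distinct on an open set of large $\lambda$, where $\log\rho_j\sim\ell\nu/\zeta_j$. By analyticity, the periodic Evans function is $\prod_j(\ee^{2\pi\im\xi}-\rho_j)$ for all $\lambda$. Its zeros are the eigenvalues of $L_\xi$, counted with algebraic multiplicity~\cite{Gar93}.

If $\abs{\rho_j}=1$ then $Q(\zeta_j)\le0$, so all eigenvalues are imaginary. By symmetry let $\nu=\im\beta$ with $\beta\ge0$. There is always a root $\zeta_3\le e_3$. The other two satisfy $e_2\le\zeta_2\le\zeta_1\le e_1$ until they merge at some $\beta=\beta_*$, and they are non-real afterwards. For the real roots, \eqref{eq:rho} gives
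\[
 \rho_j=\ee^{\im\gamma_j(\beta)},\qquad\gamma_j(0)=0,\qquad\gamma_j'=4\ell\,\frac{\zeta_j-\bar q}{Q'(\zeta_j)}\neq0.
\]
We claim that
\begin{equation}\label{eq:order}
 \gamma_2'<\gamma_3'<0<\gamma_1'\qquad\text{on }[0,\beta_*).
\end{equation}
The signs are clear. The first inequality says that $\zeta_1-\bar q$ exceeds the harmonic mean of $\zeta_1-\zeta_2$ and $\zeta_1-\zeta_3$. Equivalently, the concave polynomial $6\zeta(\zeta-\bar q)-Q'(\zeta)$ is positive at $\zeta_1\in(0,e_1]$. It is positive at $0$, since $Q'(0)<0$. At $e_1$ we use the half-period identity
\[
 (e_1-q(x))(e_1-q(x+\ell/2))=(e_1-e_2)(e_1-e_3).
\]
It shows that $e_1-\bar q$ is at least the geometric mean of $e_1-e_2$ and $e_1-e_3$, which exceeds their harmonic mean. Concavity now gives \eqref{eq:order}.

Since $\gamma_1-\gamma_2=2\pi$ at $\beta_*$, the unimodular multipliers are distinct for all $\beta>0$, except that $\rho_1=\rho_2$ at $\beta_*$. A single vanishing factor of the Evans function has a simple zero, because $\gamma_j'\ne0$. At $\beta_*$, the product of the two merging factors vanishes to first order in $\beta-\beta_*$, because $\mathrm d\rho/\mathrm d\zeta\ne0$ and $Q''\ne0$ there. So every non-zero eigenvalue is simple.

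At $\lambda=0$ all $\rho_j$ equal $1$. Hence zero is an eigenvalue only for $\xi=0$, where it has multiplicity three. This gives \ref{S3} and, by Lemma~\ref{Lem:S1}, also \ref{S1}. The three small eigenvalues are $-8\pi\im\xi/\gamma_j'(0)+o(\xi)$, so \eqref{eq:order} and Lemma~\ref{Lem:critical} give \ref{S2}. Finally, for fixed $(k,M)$ the cnoidal waves with a crest at $\theta=0$ form a curve, along which $P$ is strictly monotone by \ref{S1}. So $p$ is a global coordinate, and compact families continue to small $\delta$ by the implicit function theorem. This proves Theorem~\ref{Thm:examples}~ii).\qed

\end{document}
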